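\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}^n}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}^{n-1}}
\newcommand{\e}{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\step}[1]{\medskip\noindent{\it #1}}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1.}}
\newcommand{\fin}{\hfill$\Box$\medskip}

\begin{document}

\title[Convergence of thresholding schemes]{UNCONDITIONAL CONVERGENCE OF
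THRESHOLDING SCHEMES TO BRAKKE'S MEAN CURVATURE FLOW}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the thresholding scheme of Merriman, Bence and Osher and its
nonlocal, volume preserving variant. For general data, the convergence of
the first to a Brakke flow, and of the second to a weak solution, had been
proved only under the assumption that no energy is lost in the limit. We
remove this assumption for two phases, in every dimension and for every
initial set of finite perimeter. The limit interface has finite measure at
all positive times, and the limit of the energy is an integral varifold at
almost all times.
\end{abstract}

\maketitle

\section{Introduction}

Thresholding is a widely used algorithm for moving an interface by its mean
curvature. We work on the flat torus $\T=\R^n/\Z^n$, $n\ge2$, and describe a
set $\Omega$ by the function $\sigma=2\1_\Omega-1$. Given a time step $h>0$
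and a set $\Omega_0$, the sets $\Omega_k$ are defined by
\begin{equation}\label{scheme}
\sigma_k=\sign\big(e^{h\Delta}\sigma_{k-1}+\theta_k\big),\qquad k\ge1 .
\end{equation}
We consider two choices of the threshold.

\smallskip\noindent{\bf (MBO)} $\theta_k=0$, as in Merriman, Bence and Osher
\cite{MBO}.

\smallskip\noindent{\bf (RW)} $\theta_k\in(-1,1)$ is chosen so that
$|\Omega_k|=|\Omega_0|$, as in Ruuth and Wetton \cite{RW}.

\smallskip\noindent
Both schemes are well defined, because $e^{h\Delta}\sigma$ is analytic and is
constant only if $\sigma$ is. The expected limit is the flow with outer
normal velocity
\begin{equation}\label{flow}
V=-(\text{mean curvature})+\lambda(t).
\end{equation}
For (MBO), $\lambda=0$. For (RW), $\lambda$ is the Lagrange multiplier of the
volume constraint; it is approximated by
$\lambda_k=\sqrt{\pi/h}\,\theta_k$.

The scheme (MBO) preserves inclusions. Using this, Evans \cite{Ev} and
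Barles and Georgelin \cite{BG} proved that it converges to the level-set
flow. This does not identify the limit if the level-set flow fattens, and it
gives no information on the area. The scheme (RW) does not preserve
inclusions.

Esedo\=glu and Otto \cite{EO} discovered that thresholding is a minimizing
movement for an approximation of the perimeter. Laux and Otto deduced the
convergence to a $BV$ solution \cite{LO1} and Brakke's inequality
\cite{LO2}, and Laux and Swartz \cite{LS} treated (RW). All these theorems
assume that the time-integrated energies converge to the time-integrated
perimeter of the limit. For (MBO), this is known for smooth flows (Swartz and
Yip \cite{SY}) and for mean convex sets (Fuchs and Laux \cite{FL}).

For the Allen--Cahn equation no such assumption is needed. Ilmanen \cite{Il}
proved the convergence to a Brakke flow and Tonegawa \cite{To} proved that the
limit is integral. See Takasao \cite{Ta} for a volume preserving version, and
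Laux and Takasao \cite{LT} for a recent extension to a system. Ilmanen's proof
rests on a diffuse form of Huisken's monotonicity formula. To our knowledge,
neither such a formula nor the analogue of his theorem was available for
thresholding. We prove here the analogue of the theorems of Ilmanen, Tonegawa
and Takasao, without any monotonicity formula.

We start from two ideas of Barles, Cardaliaguet, Ley and Monneau \cite{BCLM}
on dislocation dynamics. The first is to regard a nonlocal velocity as a given
function, merely measurable in time, and to pass to the weak limit in it. The
limit set is then only known to lie between an open set and a closed set. The
second, which gives them uniqueness for expanding fronts, is that the
evolution itself makes the volume of a thin tube around the front at most its
width times a perimeter, and that this perimeter need only be controlled after
integration in time.

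We prove a tube estimate of this kind for (\ref{scheme}). It forces the limit
of the energy to be a singular measure with positive density. A new sharp
inequality for the heat flow of an indicator function (Lemma \ref{lem1d}) then
determines the structure of this measure.

\subsection{Weak solutions}

The following definition adapts that of \cite{BCLM} to the distance
formulation of Soner \cite{So}. For star-shaped sets, a related notion is used
by Kim and Kwon \cite{KK}.

\begin{Definition}\label{defweak}{\bf (Weak solutions)}\\
Let $t\mapsto\1_{\Omega(t)}$ be continuous from $[0,\infty)$ to $L^1(\T)$, let
$\lambda\in L^2_{loc}([0,\infty))$, and let $\Gamma(t)\supset\spt
D\1_{\Omega(t)}$ be compact sets. Set
$d=(2\1_{\Omega(t)}-1)\,{\rm dist}(\cdot,\Gamma(t))$, so that
$\1_{\{d>0\}}\le\1_{\Omega(t)}\le\1_{\{d\ge0\}}$ almost everywhere. We call
$(\Omega,\Gamma,\lambda)$ a weak solution of (\ref{flow}) if
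$$\partial_td\ge\Delta d+\lambda\qquad(\text{respectively }\
\partial_td\le\Delta d+\lambda)$$
in the sense of distributions, in every open subset of $\T\times(0,\infty)$ on
which $d$ is bounded and positive (respectively negative).
\end{Definition}

Our only assumption is

\smallskip\noindent{\bf (H0)} $\Omega_0\subset\T$ has finite perimeter
$P(\Omega_0)$, and $0<|\Omega_0|<1$.

\smallskip\noindent
We put $\Gamma_k=\spt D\sigma_k$. A superscript $h$ denotes the piecewise
constant interpolation: $\Omega^h(t)=\Omega_k$ for $kh\le t<(k+1)h$, and so
on. Quantities defined only for $k\ge1$ are set to $0$ for $k=0$.

\begin{Theorem}\label{th1}{\bf (Convergence to a weak solution with a sharp
interface)}\\
Assume {\bf (H0)} and consider either scheme. Every sequence $h\to0$ has a
subsequence along which $\lambda^h\rightharpoonup\lambda$ in $L^2_{loc}$ and,
for every $t\ge0$, $\Omega^h(t)\to\Omega(t)$ in $L^1$ and
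$\Gamma^h(t)\to\Gamma(t)$ in the Hausdorff sense. The limit is a weak solution
of (\ref{flow}), and
$$\sup_{0<t\le T}\cH(\Gamma(t))<\infty\qquad\text{for every }T>0.$$
\end{Theorem}

\subsection{The limit of the energy}

The energy density of \cite{EO}, normalized to approximate the area of the
interface, is
$$\mu^h_t=\frac{\sqrt\pi}{4\sqrt h}
\Big(1-\big(e^{h\Delta/2}\sigma^h(t)\big)^2\Big).$$

\begin{Theorem}\label{th2}{\bf (Rectifiability and integrality)}\\
Along a further subsequence, $\mu_t^h\,dx$ converges weakly to a measure
$\mu_t$ for every $t\ge0$. We have $\mu_0=|D\1_{\Omega_0}|$,
$\mu_t\ge|D\1_{\Omega(t)}|$ and $\spt\mu_t\subset\Gamma(t)$. For almost every
$t$,
$$\mu_t=\Theta_t\,\cH|_{M_t},$$
where $M_t$ is countably $(n-1)$-rectifiable and $\Theta_t$ is integer valued.
The associated varifold has a mean curvature vector $H$, normal to $M_t$, and
$H\in L^2(d\mu_t\,dt)$ on bounded time intervals.
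\end{Theorem}

\begin{Theorem}\label{th3}{\bf (The law of motion)}\\
(i) For {\bf (MBO)}, $(\mu_t)$ is a Brakke flow: for all $0\le t_1<t_2$ and
all smooth $\varphi\ge0$ on $\T\times[0,\infty)$,
$$\int\varphi\,d\mu_t\Big|_{t=t_1}^{t=t_2}\le\int_{t_1}^{t_2}\!\!\int
\big(\partial_t\varphi+\nabla\varphi\cdot H-\varphi|H|^2\big)\,d\mu_t\,dt .$$
(ii) For {\bf (RW)}, $|\Omega(t)|=|\Omega_0|$ and $(\mu_t)$ is an $L^2$-flow in
the sense of \cite{MR} with velocity
\begin{equation}\label{vel}
v=H+\frac{\lambda(t)}{\Theta_t}\,\nu_{\Omega(t)}\1_{\partial^*\Omega(t)},
\end{equation}
where $\nu_{\Omega(t)}$ is the outer normal. This means that, for
$\varphi\in C_c^\infty(\T\times(0,T))$,
$$\Big|\iint(\partial_t\varphi+\nabla\varphi\cdot v)\,d\mu_t\,dt\Big|\le
C_T\|\varphi\|_\infty .$$
Moreover $\mu_{t_2}(\T)+\int_{t_1}^{t_2}\!\int|v|^2\,d\mu_t\,dt\le\mu_{t_1}(\T)$
for all $0\le t_1<t_2$.
\end{Theorem}

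\begin{Remark}\rm\ \\
1. Since $\mu_t\ge|D\1_{\Omega(t)}|$ and $\Omega(t)$ is continuous in $L^1$,
the Brakke flow cannot vanish before one of the two phases does.\\
2. We do not prove the assumption of \cite{LO1,LO2,LS}, which amounts to
$\mu_t=|D\1_{\Omega(t)}|$ for almost every $t$. Our results allow higher
multiplicities, as those of \cite{Il,To,Ta} do.\\
3. The papers \cite{LO1,LO2} also cover more than two phases. Our proofs do
not.
\end{Remark}

\subsection{Organization of the paper}

Section \ref{sbasic} collects the estimates for one step of the schemes.
Section \ref{sweak} contains the tube estimate and the proof of Theorem
\ref{th1}. In Section \ref{sstruct} we study the limit of the energy at a
fixed time, and in Section \ref{smotion} we prove Theorems \ref{th2} and
\ref{th3}. The outside results that we use are stated in Appendix A. The
one-dimensional inequality is proved in Appendix B.

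\section{Some basic estimates for the schemes}\label{sbasic}

The dissipation identity below is from \cite{EO}. The idea of localizing it
is from \cite{LO2}, and the $L^2$ bound on the multiplier is from \cite{LS}.
We give all the proofs, since we need precise error terms.

We set $\e=\sqrt{2h}$, $c_0=\sqrt{\pi/8}$, $\kappa=c_0/\e$, $K=e^{h\Delta/2}$
and $G=K^2$. If $Z$ and $Z'$ are independent standard Gaussian vectors, then
$Kf=\E f(\cdot+\sqrt hZ)$ and $Gf=\E f(\cdot+\e Z)$. We write $g$ and $\Phi$
for the standard Gaussian density and distribution function on $\R$. The step
$h$ is always small. Constants $C$ and $c$ depend on $n$ and $\Omega_0$, and
those in $O(\cdot)$ may also depend on the test functions.

For $\sigma$ with values $\pm1$ we put $w=K\sigma$ and
$$\mu=\kappa(1-w^2),\qquad S=\kappa\e^2\,\nabla w\otimes\nabla w,\qquad
\Sigma=\mu I-S,\qquad\cE=\int\mu .$$
Since $1-\sigma(x)\sigma(y)=|\sigma(x)-\sigma(y)|$, we have
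\begin{equation}\label{mu}
\mu(x)=\kappa\,\E\,|\sigma(x+\sqrt hZ)-\sigma(x+\sqrt hZ')| .
\end{equation}
In particular $\cE(\sigma_0)\le P(\Omega_0)$. The formula
$\sqrt h\,\nabla w(x)=\E[Z(\sigma(x+\sqrt hZ)-w(x))]$ and the Cauchy--Schwarz
inequality give $\tr S\le2\mu$. For a smooth vector field $\xi$ we also set
$$W_\xi=K(\xi\cdot\nabla\sigma),\qquad
\omega(x)=\E\big[(1+|Z|^3)\,|\sigma(x+\sqrt hZ)-w(x)|\big].$$

\begin{Lemma}\label{lemcalc}{\bf (Expansions)}\\
Assume that $\cE(\sigma)\le P(\Omega_0)$. Then

(i) $\|\sigma(\cdot+y)-\sigma\|_1\le C(\e+|y|)$,
$\ \|\sigma-w\|_1+\|\omega\|_1\le C\e$, $\ \omega\le C$, and
$|D^jw|\le C\e^{-j}\omega$ for $j=1,2,3$;

(ii) $|W_\xi-\xi\cdot\nabla w|\le C\|D\xi\|_\infty\,\omega$ and
$$\Big|2\kappa\int wW_\xi-\int D\xi:\Sigma\Big|\le
C\|D^2\xi\|_\infty\int\omega .$$
\end{Lemma}

\pf{Lemma \ref{lemcalc}} The function $N(y)=\|\sigma(\cdot+y)-\sigma\|_1$ is
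subadditive, and $\E N(\e Z)\le C\e$ by (\ref{mu}). Averaging
$N(y)\le N(z)+N(y-z)$ over $|z|<\e$ gives $N(y)\le C\e$ for $|y|\le\e$. The
first two estimates of (i) follow. For the last one we differentiate the kernel
$K(x-y)$, after subtracting the constant $w(x)$ from $\sigma$.

In the same way,
$$W_\xi(x)=\int\dv_y\big(K(x-y)\xi(y)\big)\,(w(x)-\sigma(y))\,dy .$$
We expand $\xi$ at $x$. At order zero this gives the first estimate of (ii).
At order one, since $(y-x)K(x-y)=h\nabla_xK(x-y)$, it gives
$$|W_\xi-\xi\cdot\nabla w-h\,D\xi:D^2w|\le C\e\|D^2\xi\|_\infty\,\omega .$$
It remains to multiply by $2\kappa w$ and to integrate by parts.\fin

For $k\ge1$ we define $\delta_k=\sigma_k-\sigma_{k-1}$,
$U_k=G\sigma_{k-1}+\theta_k$ and
$$a_k=\frac{2\kappa}h\,\delta_kU_k,\qquad b_k=\frac\kappa h(K\delta_k)^2,\qquad
m_k=-2\kappa\,(K\delta_k)\nabla w_k .$$
In this section and in Section \ref{sstruct}, $\mu_k$, $S_k$, $\omega_k$ and so
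on are the quantities associated with $\sigma_k$. We have $a_k\ge0$ because
$\sigma_k=\sign U_k$. For both schemes $\theta_k\int\delta_k=0$. Expanding
$w_k^2$, we get
\begin{equation}\label{diss}
\cE_{k-1}-\cE_k=hD_k,\qquad D_k:=\int(a_k+b_k),\qquad\sum_khD_k\le P(\Omega_0).
\end{equation}
Thus Lemma \ref{lemcalc} applies to every $\sigma_k$, and
$\e D_k\le C\sqrt{D_k}$. We also note that
\begin{equation}\label{CS}
(m_k\cdot\xi)^2=2b_k\,S_k\xi\cdot\xi,\qquad
\kappa|K\delta_k|\,\omega_l\le C\e(b_k+\kappa\omega_l),\qquad
\|\delta_k\|_2^2\le C\e .
\end{equation}
The last bound follows from $\|K\delta_k\|_2^2\le hD_k/\kappa$ and
$\|\sigma_l-w_l\|_1\le C\e$. Note that $\delta_k^2=2|\delta_k|$.

If $\sigma_{k-1}$ is not constant, we define $r_k$ and $\tilde\lambda_k$ by
$$G\sigma_{k-1}=2\Phi(r_k/\e)-1,\qquad\theta_k=2\Phi(h\tilde\lambda_k/\e)-1 .$$
Then $\sigma_k=\sign(r_k+h\tilde\lambda_k)$. The function $r_k$ is
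$1$-Lipschitz, because among the sets $A$ of given Gaussian measure,
$\E[Z_1\1_A(Z)]$ is largest for a half-space. For (MBO) we always put
$\tilde\lambda_k=0$.

\begin{Lemma}\label{lemvar}{\bf (First variation and bounds on the
threshold)}\\
For every smooth vector field $\xi$,
\begin{multline}\label{var}
\Big|\int(D\xi:\Sigma_k+m_k\cdot\xi)-\lambda_k\int_{\Omega_k}\dv\xi\Big|\\
\le C\e\big(\|D\xi\|_\infty+\|D^2\xi\|_\infty\big)\int(b_k+\kappa\omega_k).
\end{multline}
Moreover $|\lambda_k|\le C(1+\sqrt{D_k})$ and $h|\tilde\lambda_k|\le C\e$.
Consequently $1-\theta_k^2\ge c$, $|\tilde\lambda_k|\le C|\lambda_k|$ and
$|\tilde\lambda_k-\lambda_k|\le C\e\lambda_k^2$.
\end{Lemma}

\pf{Lemma \ref{lemvar}} We have $\int\sigma_k\dv(\xi U_k)=\int\dv(\xi|U_k|)=0$
and $U_k=K(w_k-K\delta_k)+\theta_k$. With $W_\xi$ associated with $\sigma_k$,
this reads
\begin{equation}\label{exact}
2\kappa\int(w_k-K\delta_k)W_\xi=\lambda_k\int_{\Omega_k}\dv\xi .
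\end{equation}
Now (\ref{var}) follows from Lemma \ref{lemcalc} and (\ref{CS}).

The other claims only concern (RW). Take
$\xi=\nabla\Delta^{-1}(e^{\tau\Delta}\sigma_k-\bar\sigma)$, where
$\bar\sigma=\int\sigma_0$. By Lemma \ref{lemcalc} (i),
$\int\sigma_k\dv\xi\ge1-\bar\sigma^2-C(\e+\sqrt\tau)\ge c$ for a small fixed
$\tau$. Since $\int|m_k|\le C\sqrt{D_k}$, (\ref{var}) gives the bound on
$\lambda_k$.

Next, $|\{r_k>0\}\triangle\Omega_{k-1}|\le\|\sigma_{k-1}-G\sigma_{k-1}\|_1\le
C\e$. By the volume constraint, the region where $r_k$ lies between $0$ and
$-h\tilde\lambda_k$ has volume at most $C\e$. For $\tau$ in this range, the set
$\{r_k>\tau\}$ has volume close to $|\Omega_0|$, hence perimeter at least $c$.
The coarea formula gives $ch|\tilde\lambda_k|\le C\e$. The last claims follow
by expanding $\Phi$ at $0$.\fin

\begin{Lemma}\label{lemloc}{\bf (Local energy balance)}\\
For every smooth function $\varphi$,
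\begin{multline}\label{loc}
\frac1h\int\varphi(\mu_k-\mu_{k-1})=\int\big(\nabla\varphi\cdot m_k-\varphi(a_k+b_k)\big)\\
+\frac{\lambda_k}{2h}\int(K\varphi)\delta_k+O\big(\e(1+D_k)\big)
\end{multline}
and
\begin{equation}\label{vol}
\frac1h\Big|\int\varphi\,\delta_k\Big|\le
C\|\varphi\|_\infty\sqrt{D_k}+O\big(\sqrt\e\,(1+\sqrt{D_k})\big).
\end{equation}
\end{Lemma}

\pf{Lemma \ref{lemloc}} Write $\sigma=\sigma_{k-1}$, $w=w_{k-1}$ and
$\delta=\delta_k$.

\step{1. Proof of (\ref{loc}).} The left-hand side equals
$-\int\varphi b_k-\frac{2\kappa}h\int\delta\,K(\varphi w)$. The $j$-th
derivative of
$\tau\mapsto e^{(h/2-\tau)\Delta}(e^{\tau\Delta}\varphi\;e^{\tau\Delta}w)$ is
$$(-2)^je^{(h/2-\tau)\Delta}\big(D^je^{\tau\Delta}\varphi\cdot D^je^{\tau\Delta}w\big).$$
Since $|D^3w|\le C\e^{-3}$, Taylor's formula on $[0,h/2]$ gives
$$K(\varphi w)=(K\varphi)(U_k-\theta_k)+
K\Big(h\nabla\varphi\cdot\nabla w-\frac{h^2}2D^2\varphi:D^2w\Big)+O(\e^3).$$
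We multiply by $2\kappa\delta/h$ and integrate. By (\ref{CS}), the term with
$D^2w$ and the remainder contribute $O(\e(1+D_k))$. Replacing $K\varphi$ by
$\varphi$ in front of $a_k$ costs $O(hD_k)$. So does replacing $\nabla w$ by
$\nabla w_k$, because $2\kappa K\delta\,\nabla K\delta=h\nabla b_k$. This
proves (\ref{loc}).

\step{2. Proof of (\ref{vol}).} Let
$\psi(x)=\E|\sigma(x+\sqrt hZ)-\sigma(x-\sqrt hZ)|$. The vectors
$\sqrt h(Z'\pm Z)$ are independent and distributed as $\e Z$. Hence
$1-(G\sigma)^2=K\psi$, and
$$(1-\theta_k^2)\,\delta=\delta\,K\psi+\delta\,U_k\,(G\sigma-\theta_k).$$
We multiply by $\varphi/h$ and integrate. The last term contributes at most
$C\e\|\varphi\|_\infty D_k$. For the other one we use
$$K(\varphi\delta)=\varphi K\delta+h\nabla\varphi\cdot\nabla K\delta+O(\e^2),$$
together with $\|\psi\|_1+\|\psi\|_2^2\le C\e$,
$\|K\delta\|_2\le C\e^{3/2}\sqrt{D_k}$ and
$$\|\nabla K\delta\|_2^2\le\|K\delta\|_2\|\Delta K\delta\|_2\le
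Ch^{-1}\|K\delta\|_2\|\delta\|_2\le C\sqrt{D_k}.$$
This gives (\ref{vol}).\fin

\begin{Lemma}\label{lema}{\bf (A lower bound for $a_k$)}\\
For every smooth vector field $\xi$,
$$\int_{\spt\xi}a_k\ge\lambda_k\int_{\Omega_{k-1}}\dv\xi-
\int\Big(D\xi:\Sigma_{k-1}+\frac12S_{k-1}\xi\cdot\xi\Big)+O(\e).$$
\end{Lemma}

\pf{Lemma \ref{lema}} Write $\sigma=\sigma_{k-1}$ and $U=U_k$. Let $X_h$ be
the flow of $\xi$ at time $h$, and let $\sigma'=\sigma\circ X_h^{-1}$. Then
$(\sigma'-\sigma)U\le\delta_kU$ everywhere, and $\sigma'=\sigma$ outside
$\spt\xi$. Put $\mathcal LU=\dv(\xi U)$. A change of variables and Taylor's
formula give
$$\int_{\spt\xi}a_k\ge\frac{2\kappa}h\int(\sigma'-\sigma)U
=2\kappa\int\sigma\mathcal LU+\kappa h\int\sigma\mathcal L^2U+
O(\kappa h^2\|\mathcal L^3U\|_1).$$
Since $\|D^jU\|_1\le\|D^jw\|_1\le C\e^{1-j}$, the remainder is $O(\e)$. The
first term equals $\lambda_k\int_{\Omega_{k-1}}\dv\xi-2\kappa\int wW_\xi$, to
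which Lemma \ref{lemcalc} applies. Finally, since
$K(\sigma\xi_i\xi_j)=w\xi_i\xi_j+O(\e)$,
$$\int\sigma\mathcal L^2U=\int K(\sigma\,\xi\otimes\xi):D^2w+O(1)=
-\int(\xi\cdot\nabla w)^2+O(1).$$
This proves the lemma.\fin

\section{The tube estimate and the convergence to a weak solution}\label{sweak}

The function $r_k$ plays the part of the approximate distance used for the
Allen--Cahn equation in \cite{ESS,Il}. We compare it with the true distances
$\rho_k={\rm dist}(\cdot,\Gamma_k)$, where $\rho_k=+\infty$ if $\Gamma_k$ is
empty.

\pf{Theorem \ref{th1}}

\step{1. An inequality for one step.} Let $s\ge\e$, $f_k=e^{-\rho_k/s}$ and
$\beta_k=\kappa(1-\sigma_kG\sigma_{k-1})\ge0$. We have
$\int\beta_k=\cE_{k-1}-\frac h2\int a_k\le C$. We claim that
\begin{equation}\label{onestep}
\exp\Big(\frac h{s^2}+\frac{h\tilde\lambda_k\sigma_k}s\Big)f_k\le
Gf_{k-1}+\frac{Ch}s\,\beta_k .
\end{equation}
We may assume that $\sigma_{k-1}$ is not constant, since otherwise $f_k=0$.

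Fix $x$ and $\tau\ge0$. The $\tau$-neighborhood of
$\{\rho_{k-1}>\tau,\ \sigma_{k-1}=\pm1\}$ is contained, up to a null set, in
$\{\sigma_{k-1}=\pm1\}$. The point $x+\e Z$ falls in the latter set with
probability $\Phi(\pm r_k(x)/\e)$. The Gaussian isoperimetric inequality (A1)
therefore gives
$$\PP\big(\rho_{k-1}(x+\e Z)>\tau\big)\le
\Phi\Big(\frac{r_k(x)-\tau}\e\Big)+\Phi\Big(\frac{-r_k(x)-\tau}\e\Big)=
\PP(|X|>\tau),$$
where $X=y+\e Z_1$ and $y=\sigma_k(x)r_k(x)$. With $X_-=\max(-X,0)$, it follows
that
$$Gf_{k-1}(x)\ge\E\,e^{-|X|/s}=e^{-y/s+h/s^2}-2\,\E\sinh(X_-/s).$$
By convexity, $\sinh(X_-/s)\le(\e/s)\sinh(X_-/\e)$. Given $X<0$, the variable
$X_-/\e$ has a density proportional to $e^{-\tau y/\e-\tau^2/2}$ on
$\{\tau>0\}$. Since $y\ge-h|\tilde\lambda_k|\ge-C\e$, we get
$$\E\sinh(X_-/\e)\le C\,\PP(X<0)=C\beta_k(x)/(2\kappa).$$
Finally $r_k+h\tilde\lambda_k$ is $1$-Lipschitz and vanishes on $\Gamma_k$, so
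$\rho_k(x)\ge y+h\tilde\lambda_k\sigma_k(x)$. This proves (\ref{onestep}).

\step{2. The volume of the tubes.} We integrate (\ref{onestep}) and use
$|\tilde\lambda_k|/s\le\tilde\lambda_k^2/2+1/(2s^2)$:
$$\int f_k\le\exp\Big(\frac{h\tilde\lambda_k^2}2-\frac h{2s^2}\Big)
\Big(\int f_{k-1}+\frac{Ch}s\Big).$$
By Lemma \ref{lemvar} and (\ref{diss}), $\sum_{kh\le T}h\tilde\lambda_k^2\le
C(1+T)$. Iterating, we obtain
\begin{equation}\label{tube}
|\{\rho_k<s\}|\le e\int f_k\le C_T\big(s+e^{-kh/(2s^2)}\big)
\qquad\text{for }kh\le T,\ s\ge\e .
\end{equation}

\step{3. Compactness.} The functions $\lambda^h$ are bounded in $L^2_{loc}$, and
$\tilde\lambda^h$ has the same weak limits. By (\ref{vol}), the functions
$t\mapsto\int\varphi\,\sigma^h(t)$ are asymptotically equicontinuous. By Lemma
\ref{lemcalc} (i), $\sigma^h(t)$ is precompact in $L^1$ as $h\to0$, with limits
bounded in $BV$. So, along a subsequence, $\sigma^h(t)\to\sigma(t)$ in $L^1$
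for every $t$, and $\sigma$ is continuous with values in $L^1$.

Since $e^z\ge1+z$, (\ref{onestep}) implies
\begin{equation}\label{linear}
\frac{f_k-Gf_{k-1}}h\le-\Big(\frac1{s^2}+\frac{\tilde\lambda_k\sigma_k}s\Big)f_k+
\frac Cs\,\beta_k .
\end{equation}
Take $s=1$. For smooth $\varphi\ge0$, the bounded functions
$t\mapsto\int\varphi f^h(t)$ then have uniformly bounded variation on $[0,T]$.
The $f_k$ are $1$-Lipschitz. By Helly's theorem we may assume that $f^h(t)$
converges uniformly for every $t$. Equivalently, $\Gamma^h(t)$ converges to a
compact set $\Gamma(t)$, possibly empty, which contains $\spt D\sigma(t)$.

By (\ref{tube}), for $0<t\le T$ and small $s$, an $s$-separated subset of
$\Gamma(t)$ has at most $C_Ts^{1-n}$ points. Hence $\cH(\Gamma(t))\le C_T$.

\step{4. Passage to the limit.} Since $1-\theta_k^2\ge c$, the function
$\beta_k$ tends to $0$ uniformly wherever $\rho_{k-1}$ is bounded below. Also
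$\int\beta_k\le C$. By dominated convergence in time, $\beta^h\to0$ in the sense
of distributions in any open set where $d\ne0$.

The functions $\sigma^hf^h$ converge strongly in $L^2_{loc}$, so the weak
convergence of $\tilde\lambda^h$ suffices to pass to the limit in
(\ref{linear}). In such an open set, $f=e^{-|d|/s}$ satisfies
$$(\partial_t-\Delta)\big(s(1-f)\big)\ge\Big(\frac1s+\lambda\sigma\Big)f .$$
Where $d$ is bounded, we let $s\to\infty$ and obtain
$(\partial_t-\Delta)|d|\ge\lambda\sigma$. These are the two inequalities of
Definition \ref{defweak}.\fin

\section{The structure of the limit of the energy}\label{sstruct}

For the Allen--Cahn equation, the gradient part of the energy is bounded
pointwise by the potential part \cite{Mo,Il}. Here the pointwise bound
$\tr S\le2\mu$ is too weak. The following integral inequality has the sharp
constant. It is proved in Appendix B.

\begin{Lemma}\label{lem1d}{\bf (A sharp inequality on the circle)}\\
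Let $L\ge10$, $\sigma:\R/L\Z\to\{\pm1\}$ be measurable and
$w=e^{\partial^2/4}\sigma$. Then
$$Q(\sigma):=\int(1-w^2-w'^2)\ge0 .$$
Moreover there is an even integer $N\ge0$ such that
$\big|\sqrt{c_0}\,\|w'\|_2-\sqrt N\big|\le C\sqrt{Q(\sigma)}$, with $C$
universal.
\end{Lemma}

Let now $\sigma=\pm1$ on $(\R/L\Z)^n$, with $L\ge10\e$. Write $x=(x',x_n)$ and
$K=K'K_n$, where $K'$ acts on $x'$ and $K_n$ on $x_n$. Let $z=K_n\sigma$. By
Lemma \ref{lem1d} and scaling,
$$R(x'):=\kappa\int\big(1-z^2-\e^2(\partial_nz)^2\big)\,dx_n\ge0 .$$
Let $p=(p',p_n)$ denote $\e$ times the Fourier frequency. With the
normalization $\sum|\hat\sigma|^2=\int\sigma^2$, Parseval's identity gives
\begin{equation}\label{pars}
\int(\mu-S_{nn})=\int R\,dx'+\kappa\sum_p(1+p_n^2)\,e^{-p_n^2/2}
\big(1-e^{-|p'|^2/2}\big)|\hat\sigma(p)|^2 .
\end{equation}
Since $1-e^{-\tau}\ge\tau e^{-\tau}$, the last term is at least
$\frac12\int(\tr S-S_{nn})$. Therefore
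\begin{equation}\label{key}
\int(S_{nn}+\tr S)\le2\int\mu .
\end{equation}
We localize this inequality by reflection.

\begin{Lemma}\label{lemrefl}{\bf (Reflection)}\\
Let $\sigma_j=\pm1$ on $\R^n$ and $\e_j\to0$. Assume that $\mu(\sigma_j)$
converges weakly to a Radon measure which does not charge the boundary of an
open cube $\mathcal Q$. Let $\tilde\sigma_j$ be the periodic extension of
$\sigma_j|_{\mathcal Q}$ by even reflections. Then
$\mu(\tilde\sigma_j)-\mu(\sigma_j)$ and $S(\tilde\sigma_j)-S(\sigma_j)$ tend to
$0$ in $L^1(\mathcal Q)$.
\end{Lemma}

\pf{Lemma \ref{lemrefl}} On compact subsets of $\mathcal Q$ the differences
are exponentially small. For $x,y\in\mathcal Q$, no reflected image of $y$ is
closer to $x$ than $y$. So the sum of $K(x-\cdot)$ over these images is at most
$2^nK(x-y)$, up to an exponentially small term. By (\ref{mu}),
$\mu(\tilde\sigma_j)\le4^n\mu(\sigma_j)+o(1)$ uniformly in $\mathcal Q$.
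Together with $\tr S\le2\mu$, this controls a neighborhood of
$\partial\mathcal Q$.\fin

\begin{Proposition}\label{propstat}{\bf (The limit at a fixed time)}\\
Let $h\to0$ and $k=k(h)\ge1$ be such that $D_k$ is bounded. Assume that $\mu_k$
converges weakly to a measure $\bar\mu$ with $\cH(\spt\bar\mu)<\infty$. Then
$\bar\mu=\Theta\,\cH|_M$, with $M$ countably rectifiable and $\Theta$ integer
valued. Moreover $S_k\rightharpoonup\nu\otimes\nu\,\bar\mu$, where $\nu$ is a
unit normal to $M$.
\end{Proposition}

The use of (A2) in the proof follows De Philippis, De Rosa and Ghiraldin
\cite{DDG}, and the use of (A4) follows Allard \cite{Al2}.

\pf{Proposition \ref{propstat}} The claimed limit of $S_k$ depends only on
$\bar\mu$, so we may pass to subsequences. We assume that
$S_k\rightharpoonup\bar S\,\bar\mu$, with $\bar S\ge0$, and that
$$\gamma_k:=b_k+\kappa(\omega_k+|\sigma_k-w_k|)$$
converges weakly to a finite measure $\gamma$.

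\step{1. A local bound on the first variation.} The numbers $\lambda_k$ are
bounded, and $|m_k|+|\nabla w_k|\le C\gamma_k$. We write
$$2\int_{\Omega_k}\dv\xi=\int(\sigma_k-w_k)\dv\xi-\int\xi\cdot\nabla w_k .$$
If $\xi$ is supported in a ball $B_r$, then $W_\xi$ is exponentially small
outside the concentric ball $B_{2r}$. The error terms in (\ref{var}), which come
from (\ref{exact}), can thus be restricted to $B_{2r}$. We obtain
\begin{equation}\label{locvar}
\Big|\int D\xi:\Sigma_k\Big|\le C\big(\|\xi\|_\infty+\e\|D\xi\|_\infty+
\e\|D^2\xi\|_\infty\big)\Big(\int_{B_{2r}}\gamma_k+o(1)\Big),
\end{equation}
where $o(1)$ does not depend on $\xi$, and $C$ depends also on the bound on
$D_k$. In particular, the divergence of $(I-\bar S)\bar\mu$ is a finite measure.

\step{2. Rectifiability.} Fix a unit vector $e$. By Lemma \ref{lemrefl} and
(\ref{key}), the integral of $2-\bar Se\cdot e-\tr\bar S$ against $\bar\mu$ is
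nonnegative on every small cube with an edge parallel to $e$ and with
$\bar\mu$-negligible boundary. Using generic grids and a countable dense set of
directions, we find that, $\bar\mu$-almost everywhere,
\begin{equation}\label{alg}
\bar Se\cdot e+\tr\bar S\le2\qquad\text{for all unit vectors }e .
\end{equation}
The measure $\bar\mu$ is singular with respect to the Lebesgue measure. By (A2),
at $\bar\mu$-almost every point there is a unit vector $\nu$ with
$\bar S\nu=\nu$. Then (\ref{alg}) gives $\tr\bar S\le1$, and so
$\bar S=\nu\otimes\nu$.

Thus the varifold with weight $\bar\mu$ and planes $\nu^\perp$ has bounded first
variation. Since $\cH(\spt\bar\mu)<\infty$, the upper $(n-1)$-density of
$\bar\mu$ is positive $\bar\mu$-almost everywhere. By (A3), this varifold is
rectifiable. It remains to show that its density is an integer.

\step{3. Blow-up.} At $\bar\mu$-almost every point $x_0$, the measure $\bar\mu$
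has an approximate tangent plane with some multiplicity $\Theta$, the matrix
$\nu\otimes\nu$ is approximately continuous, and $\gamma(B_r(x_0))=O(r^{n-1})$.
We fix such a point and take $\nu(x_0)=e_n$.

Choose $r_j\to0$, then $h_j\to0$ fast enough, and set
$\sigma^j(x)=\sigma_k(x_0+r_jx)$ and $\e_j=\sqrt{2h_j}/r_j\to0$. From now on
$\mu$, $S$, $K$ and $\kappa$ are computed with $\e_j$. By a diagonal choice,
$$\mu(\sigma^j)\rightharpoonup\Theta\,\cH|_{\{x_n=0\}},\qquad
S(\sigma^j)\rightharpoonup\Theta\,e_n\otimes e_n\,\cH|_{\{x_n=0\}} .$$
For $\xi$ supported in $\mathcal Q=(-1,1)^n$, (\ref{locvar}) becomes
\begin{equation}\label{blow}
\Big|\int D\xi:\Sigma(\sigma^j)\Big|\le o(1)\|\xi\|_{C^1}+C\e_j\|D^2\xi\|_\infty .
\end{equation}
By Lemma \ref{lemrefl}, we may replace $\sigma^j$ by its reflected extension to
$(\R/4\Z)^n$. This preserves (\ref{blow}) and the limits in $\mathcal Q$. The
left-hand side of (\ref{pars}), which we call $\Delta_j$, tends to $0$.

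\step{4. The energy on vertical lines.} Integrating over $x_n\in\R/4\Z$, we set
$$M_j(x')=\int\mu(\sigma^j)\,dx_n,\qquad
N_j(x')=\kappa\e_j^2\int(\partial_nz)^2\,dx_n .$$
Then $M_j\rightharpoonup2\Theta$ on $(-1,1)^{n-1}$, and
$$M_j=K'(N_j+R)+\kappa\int\big(K'(z^2)-w^2\big)\,dx_n .$$
The last term is nonnegative. By (\ref{pars}), its integral and that of $R$ are
at most $\Delta_j$. Hence $\|M_j-K'N_j\|_1\le2\Delta_j$.

For $y\in\R^{n-1}$ we have
$|e^{ip'\cdot y/\e_j}-1|^2\le C(1+|y|/\e_j)^2(1-e^{-|p'|^2/2})$. So (\ref{pars})
also gives
$$\kappa\e_j^2\,\|\partial_nz(\cdot+y)-\partial_nz\|_2^2\le
C(1+|y|/\e_j)^2\Delta_j .$$
By the Cauchy--Schwarz inequality,
$\|N_j(\cdot+y)-N_j\|_1\le C(1+|y|/\e_j)\sqrt{\Delta_j}$.

Choose $\ell_j\to\infty$ so slowly that $\ell_j(\sqrt{\Delta_j}+\e_j)\to0$. Let
$\vartheta_j$ be an even mollifier in $x'$ at scale $\ell_j\e_j$, and let
$u_j=\vartheta_j*M_j\ge0$. The preceding estimates give $\|u_j-N_j\|_1\to0$.

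\step{5. Integrality.} Let $B'$ be the ball of radius $1/2$ in $\R^{n-1}$ and
let $\eta\in C^1_c(B';\R^{n-1})$. Fix $\zeta\in C_c^\infty(-1,1)$ equal to $1$
near $0$. We apply (\ref{blow}) to the horizontal field
$\xi=\zeta(x_n)\,(\vartheta_j*\eta)(x')$, for which
$\e_j\|D^2\xi\|_\infty\le C\ell_j^{-1}\|\eta\|_{C^1}$.

The product $D\xi:S$ does not involve $S_{nn}$. The other entries of $S$ tend to
$0$ in $L^1(\mathcal Q)$, because $S\ge0$ and $\int_{\mathcal Q}(\tr S-S_{nn})\to0$.
The function $(1-\zeta)\mu$ also tends to $0$ in $L^1(\mathcal Q)$. Therefore
$$\Big|\int u_j\dv\eta\Big|\le o(1)\,\|\eta\|_{C^1},$$
uniformly in $\eta$. By (A4), $u_j\to2\Theta$ in $L^1_{loc}(B')$, and the same
holds for $N_j$. Along a subsequence, there is a point $x'$ at which
$N_j(x')\to2\Theta$ and $R(x')\to0$. By the second part of Lemma \ref{lem1d},
$2\Theta$ is an even integer.\fin

\section{The law of motion}\label{smotion}

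\pf{Theorems \ref{th2} and \ref{th3}}

\step{1. Convergence at every time.} By Lemmas \ref{lemvar} and \ref{lemloc},
the left-hand side of (\ref{loc}) is $O(1+D_k)$. So the functions
$t\mapsto\int\varphi\mu^h_t$ have uniformly bounded variation on $[0,T]$. By
Helly's theorem we may assume that $\mu^h_t\rightharpoonup\mu_t$ for every $t$.
Since $\mu^h_t$ is exponentially small at a positive distance from
$\Gamma^h(t)$, we have $\spt\mu_t\subset\Gamma(t)$.

For fixed $Z$ and $Z'$, the functions
$\kappa(\sigma^h(\cdot+\sqrt hZ)-\sigma^h(\cdot+\sqrt hZ'))$ converge in the
sense of distributions to $c_0\,Y\cdot D\sigma(t)$, where $Y=(Z-Z')/\sqrt2$. By
(\ref{mu}) and Fatou's lemma,
$$\mu_t\ge c_0\,\E|Y\cdot D\sigma(t)|=|D\1_{\Omega(t)}| .$$
At $t=0$ equality holds, because $\cE(\sigma_0)\le P(\Omega_0)$.

\step{2. The limit of $S^h$.} By (\ref{diss}) and Fatou's lemma,
$\liminf D^h(t)<\infty$ for almost every $t$. For such $t>0$, Theorem \ref{th1}
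and Proposition \ref{propstat} show that $\mu_t=\Theta_t\cH|_{M_t}$, with
$\Theta_t$ integer valued. They also show that
$S^h(t)\rightharpoonup\nu\otimes\nu\,\mu_t$ along every subsequence on which
$D^h(t)$ is bounded.

The set $\{t:D^h(t)>A\}$ has measure at most $P(\Omega_0)/A$. We apply dominated
convergence outside this set and then let $A\to\infty$. With
$d\mu=d\mu_t\,dt$, we obtain
$$S^h\rightharpoonup\nu\otimes\nu\,\mu,\qquad
\Sigma^h\rightharpoonup(I-\nu\otimes\nu)\,\mu\qquad\text{on }\T\times(0,\infty).$$

\step{3. The velocity.} Along a further subsequence, $a^h$, $b^h$ and $m^h$
converge weakly to measures $a$, $b$ and $m$ on $\T\times(0,\infty)$. By
(\ref{CS}), for every compactly supported smooth field $\xi$,
$$\Big|\int\xi\cdot dm\Big|^2\le2\,b(\spt\xi)\int(\xi\cdot\nu)^2\,d\mu .$$
Hence $m=v\mu$, where $v\in L^2(\mu)$ is parallel to $\nu$.

We integrate (\ref{var}) in time. Since $\Omega^h$ converges strongly and
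$\lambda^h$ weakly, the limit is
\begin{equation}\label{limvar}
\int\big((I-\nu\otimes\nu):D\xi+v\cdot\xi\big)\,d\mu=
\int\lambda(t)\int_{\Omega(t)}\dv\xi\,dx\,dt .
\end{equation}
Recall that $|D\1_{\Omega(t)}|\le\mu_t$. So (\ref{limvar}) says that, for almost
every $t$, the varifold has a mean curvature vector $H$ related to $v$ by
(\ref{vel}). This vector is normal and is square integrable on bounded time
intervals. Theorem \ref{th2} is proved.

\step{4. The dissipation.} Let $\xi$ have compact support in an open set $O$.
By Step 3 for $b$, and by Lemma \ref{lema} and (\ref{limvar}) for $a$,
$$\min\big(a(O),b(O)\big)\ge\int\Big(v\cdot\xi-\frac12(\xi\cdot\nu)^2\Big)\,d\mu .$$
Letting $\xi$ tend to $v\1_O$ in $L^2(\mu)$, we get $a\ge\frac12|v|^2\mu$ and
$b\ge\frac12|v|^2\mu$. Therefore
\begin{equation}\label{ab}
a+b\ge|v|^2\mu .
\end{equation}

\step{5. Conclusion.} We apply (\ref{loc}) to $\varphi(\cdot,kh)$, multiply by
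$h$ and sum over $t_1<kh\le t_2$. The errors add up to $O(\e)$. Since
$\int|m^h|\,dx$ is bounded in $L^2(dt)$, the term with $m^h$ does not
concentrate at $t_1$ or $t_2$.

For (MBO) we have $\lambda_k=0$ and $v=H$. Then (\ref{ab}) gives Brakke's
inequality.

For (RW), the energy inequality follows from (\ref{diss}) and (\ref{ab}). If
$\varphi$ has compact support in $\T\times(0,T)$, the terms with $a_k+b_k$ add
up to at most $P(\Omega_0)\|\varphi\|_\infty$. By (\ref{vol}) and Lemma
\ref{lemvar}, those with $\lambda_k$ add up to at most
$C_T\|\varphi\|_\infty+o(1)$. This proves (ii).\fin

\section*{Appendix A: four results used in the proofs}

\noindent{\bf (A1)} (Gaussian isoperimetric inequality \cite{Bo}.) Let
$A\subset\R^n$ be a Borel set with $\PP(Z\in A)=\Phi(\alpha)$, and let $A_\tau$
be its $\tau$-neighborhood. Then $\PP(Z\in A_\tau)\ge\Phi(\alpha+\tau)$.

\smallskip\noindent{\bf (A2)} (De Philippis and Rindler \cite{DR}.) Let $\Sigma$
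be a measure with values in the $n\times n$ matrices whose divergence is a
measure. Then $d\Sigma/d|\Sigma|$ has rank at most $n-1$ almost everywhere with
respect to the singular part of $|\Sigma|$.

\smallskip\noindent{\bf (A3)} (Allard's rectifiability theorem
\cite[5.5]{Al1}.) An $(n-1)$-varifold with locally bounded first variation,
whose weight has positive upper $(n-1)$-density almost everywhere, is
rectifiable.

\smallskip\noindent{\bf (A4)} (Allard's strong constancy lemma
\cite[Section 1]{Al2}.) Let $u_j\ge0$ be bounded in $L^1(B)$, where $B$ is a
ball. Assume that $\nabla u_j=\dv X_j+Y_j$, where $X_j$ and $Y_j$ are measures
whose masses tend to $0$. Then there are constants $c_j$ such that
$u_j-c_j\to0$ in $L^1_{loc}(B)$.

\smallskip
By the Hahn--Banach theorem, the assumption of (A4) on $\nabla u_j$ holds if
$|\int u_j\dv\eta|\le o(1)\|\eta\|_{C^1}$ uniformly for $\eta\in C_c^1(B)$.

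\section*{Appendix B: the inequality on the circle (proof of Lemma \ref{lem1d})}

Let $J=g-g''$, so that $J(s)=(2-s^2)g(s)$ and $\hat J(p)=(1+p^2)e^{-p^2/2}>0$.
For an $L$-periodic function $f$ we put
$$B(f)=\int_0^Lf\,(J*f)=\|e^{\partial^2/4}f\|_{H^1}^2 .$$
Thus $Q(\sigma)=L-B(\sigma)$.

\step{1. A comparison function.} We maximize
$F(\tau)=B(\tau)-\frac14B(\tau-\sigma)$ over the periodic functions with
$|\tau|\le1$. Since $F$ is weakly-$*$ continuous, there is a maximizer $\tau$.
For every $f$,
$$F(\tau+f)-F(\tau)=2\int fu+\frac34B(f),\qquad
u=J*\Big(\frac34\tau+\frac14\sigma\Big).$$
As $B(f)>0$ for $f\ne0$, the analytic function $u$ is not identically zero, and
$\tau=\sign u$. In particular $\tau$ has a finite, even number $N$ of jumps in a
period. The inequality $F(\tau)\ge F(\sigma)$ reads
\begin{equation}\label{comp}\tag{B.1}
Q(\tau)+\frac14B(\tau-\sigma)\le Q(\sigma).
\end{equation}

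\step{2. Consecutive jumps are more than $1$ apart.} Suppose that an interval
$I$ between two consecutive jumps has length $\ell\le1$. Taking $f=-2\tau\1_I$,
we get $\int_I|u|\ge\frac34B(\1_I)$.

We have $J''=(\mathsf H_2-\mathsf H_4)g$, where the $\mathsf H_j$ are the Hermite
polynomials, which are orthogonal with $\int\mathsf H_j^2g=j!$. By the
Cauchy--Schwarz inequality, $|u''|\le\|J''\|_{L^1(\R)}\le\sqrt{26}$. Since $u$
vanishes at both ends of $I$,
$$\int_I|u|\le\frac{\sqrt{26}}{12}\,\ell^3\le0.43\,\ell^2 .$$
On the other hand, for $|s|\le1$ we have $J(s)\ge2g(0)(1-s^2)$, and
$\sum_{j\ne0}|J(s+jL)|<10^{-3}$ because $L\ge10$. Hence
$$\frac34B(\1_I)\ge\frac34\,\ell^2\Big(\frac2{\sqrt{2\pi}}\cdot\frac56-10^{-3}\Big)
\ge0.49\,\ell^2 ,$$
a contradiction.

\step{3. The sign of $Q$.} Let $(x_i)_{i\in\Z}$ be the jumps of $\tau$ in
increasing order, and let $\ell_i=x_{i+1}-x_i>1$. If there is no jump, the sums
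below are empty. The function $q(s)=|s|\,\Phi(-|s|)$ vanishes at $0$, and $q''$
is the Dirac mass at $0$ minus $J$. It is strictly decreasing on $[1,\infty)$,
because $\Phi(-s)<g(s)/s$. The measure $\tau'$ consists of alternating masses
$\pm2$ at the points $x_i$. Hence
\begin{align*}
Q(\tau)=-\int\tau'\,(q*\tau')&=8\sum_{i=1}^N\sum_{l\ge1}(-1)^{l+1}q(x_{i+l}-x_i)\\
&\ge8\sum_{i=1}^N\big(q(\ell_i)-q(\ell_i+1)\big)\ge0 .
\end{align*}
By (\ref{comp}), $Q(\sigma)\ge0$.

\step{4. The number of jumps.} Let $\bar w=e^{\partial^2/4}\tau$. Since
$4c_0g(0)=1$,
$$c_0\|\bar w'\|_2^2=c_0\int\tau'\,(g*\tau')=
N+8c_0\sum_{i=1}^N\sum_{l\ge1}(-1)^lg(x_{i+l}-x_i).$$
Each inner sum is at most $g(\ell_i)$ in absolute value. For $\ell\ge1$ we have
$g(\ell)\le C(q(\ell)-q(\ell+1))$, because $q(\ell)\sim g(\ell)$ as
$\ell\to\infty$. By Step 3,
$$\big|c_0\|\bar w'\|_2^2-N\big|\le CQ(\tau)\le CQ(\sigma).$$
Finally $\|\bar w'-w'\|_2^2\le B(\tau-\sigma)\le4Q(\sigma)$ by (\ref{comp}). The
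second claim of the lemma follows.\fin

\end{document}
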